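\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cP}{\mathscr{P}}

\title{Multiple coverings with distinct odd moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no finite system of congruences with distinct odd moduli greater
than 1 covers every integer twice. Without the parity restriction, no such
system covers every integer eight times.
\end{abstract}

\maketitle

\section{Introduction}

A finite system of congruences
\[
 a_m \bmod m, \qquad m \in \cM,
\]
is called distinct when its moduli are different from one another and exceed 1.
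It is a $k$-fold covering if each integer satisfies at least $k$ of the
congruences, and a covering if this holds with $k=1$. Distinct coverings first
appeared in work of Erd\H{o}s \cite{E50}. Hough \cite{H15} showed that their
least modulus is bounded. The other classical question, due to Erd\H{o}s and
Selfridge, is whether the moduli of a distinct covering can all be odd.

Progress on this question has come from ruling out special sets of moduli.
Hough and Nielsen \cite{HN19} proved that the least common multiple of the
moduli of an odd distinct covering is divisible by 3. Balister, Bollob\'as,
Morris, Sahasrabudhe and Tiba proved that it is divisible by 9 or 15
\cite{BBMST22} and is not square-free \cite{BBMST21}. Recently Dai, Li, Li and
Yi \cite{DLLY26} showed that it is divisible by 45, and that some modulus is at
most 9. This paper places no restriction on the odd moduli and weakens the
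conclusion by one congruence.

\begin{theorem}\label{main}
For every distinct system of congruences with odd moduli there is an integer
which satisfies at most one of the congruences.
\end{theorem}

The odd modulus problem asks whether `at most one' can be replaced by `none'.
We do not settle this, and it remains open. Theorem \ref{main} does contain the
theorem of Hough and Nielsen, because a distinct covering with moduli prime to
6 can be enlarged to an odd distinct 2-fold covering; see Appendix
\ref{consequences}.

The argument also applies when even moduli are allowed.

\begin{theorem}\label{general}
For every distinct system of congruences there is an integer which satisfies
at most seven of the congruences.
\end{theorem}

Distinct 3-fold coverings exist \cite{Ha15}, so the largest $k$ for which there
is a distinct $k$-fold covering lies between 3 and 7. When each modulus may be
used $s$ times, Balister and Walker Mackay \cite{BW26} have found the
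asymptotic size of the largest $k$ as $s \to \infty$.

Schinzel \cite{S67} showed that if no odd distinct covering exists, then for
every $f$ as in the next statement, $x^n+f(x)$ is irreducible for all $n$ in
some arithmetic progression. Theorem \ref{main} gives an unconditional
approximation to this.

\begin{corollary}\label{polynomial}
Let $f \in \zed[x]$ satisfy $f(0)\neq 0$, $f(1) \neq -1$ and $f \neq 1$. There
is an infinite arithmetic progression of $n$ for which $x^n+f(x)$ has at most
three irreducible factors, counted with multiplicity.
\end{corollary}

\section{Set-up}

Fix a distinct system with set of moduli $\cM$, and let
\[
 w(x) = \#\{m \in \cM : x \equiv a_m \bmod m\}.
\]
Since $w$ takes integer values, Theorems \ref{main} and \ref{general} follow if
there is a probability measure under which $w$ has mean less than 2,
respectively less than 8. The uniform measure gives mean $\sum 1/m$, which can
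be arbitrarily large. We use instead the distorted measure of \cite{BBMST22}, a
development of the method of \cite{H15} and \cite{HN19}. The distortion method
was applied to multiple coverings in \cite{BW26}.

Let $\cP$ be a set of primes containing all prime factors of the moduli. For
each $p \in \cP$ choose an integer threshold $0 \leq T_p \leq p-2$, and put
\[
 r_p = p-1-T_p, \qquad
 \lambda_p = \sum_{q \in \cP,\ q<p} \log\left(1+\frac{1}{r_q}\right), \qquad
 \lambda_p^+ = \lambda_p + \log\left(1+\frac{1}{r_p}\right).
\]
Throughout, $Z_\lambda$ is a Poisson variable of mean $\lambda$, so that
$\E\, c^{Z_\lambda} = e^{(c-1)\lambda}$. Auxiliary random variables appearing in
the same expression are independent. Write $u_+ = \max(u,0)$ and
\[
 H_T(\lambda) = \E\left(2^{Z_\lambda} - T\right)_+ .
\]
Both theorems are consequences of the following estimate.

\begin{theorem}\label{mean}
For any choice of thresholds there is a probability measure on the residues
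modulo a common multiple of the moduli, under which
\begin{equation}\label{mean_bound}
 \E\, w \leq \sum_{p \in \cP} \frac{H_{T_p}(\lambda_p)}{r_p}.
\end{equation}
\end{theorem}

Raising $T_p$ tends to lower the term at $p$, at the price of increasing
$\lambda_q$ for every $q>p$. In \cite{H15}, \cite{HN19} and \cite{BBMST22} the
contribution of each stage is bounded through low moments. A sharper comparison,
valid for all increasing convex functions, is given in \cite{DLLY26}, and a
related convexity argument appears independently in \cite{BW26}. It bounds each
stage in terms of a product of independent variables, one for each earlier
prime, whose distribution is then computed by machine in \cite{DLLY26}. The new
step here is to dominate that product by $2^{Z_\lambda}$. The earlier primes
then enter only through the single number $\lambda_p$, and the sum over primes
can be bounded by an integral. This makes the numerical part of the proof short
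enough to do by hand.

\section{Overview of argument}

In proving Theorem \ref{mean} we may discard the primes of $\cP$ which exceed
every modulus, and so assume that $\cP$ is finite. Choose $\nu$ so that each
modulus divides $Q = \prod_{p \in \cP} p^\nu$, and let
\[
 Q_p = \prod_{q \in \cP,\ q<p} q^\nu .
\]
We choose a random residue modulo $Q$ one prime at a time, in increasing order.
At each stage we use the following construction from \cite{BBMST22}.

\begin{lemma}\label{fiber}
Let $v$ be a function on a finite set, with non-negative integer values and
uniform mean $\alpha$. Let $0 \leq \delta<1$. There is a probability measure,
of density at most $1/(1-\delta)$ with respect to the uniform measure, under
which $v$ has mean at most $(\alpha-\delta)_+/(1-\delta)$.
\end{lemma}

\begin{proof}
Let $\beta \leq \alpha$ be the proportion of points at which $v \geq 1$. If
$\beta \leq \delta$, take the uniform measure on $\{v=0\}$. Otherwise use
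density $1/(1-\delta)$ on $\{v=0\}$ and density $(1-\delta/\beta)/(1-\delta)$
on $\{v \geq 1\}$. The total mass is 1, and the mean of $v$ is
\[
 \frac{\alpha(1-\delta/\beta)}{1-\delta} \leq \frac{\alpha-\delta}{1-\delta}.
 \qedhere
\]
\end{proof}

Write $w = \sum_p w_p$, where $w_p$ counts only the moduli with largest prime
factor $p$. Thus $w_p$ is a function of a pair $(x \bmod Q_p,\ y \bmod p^\nu)$.
Once $x$ has been chosen, we choose $y$ from the measure given by Lemma
\ref{fiber} with $v = w_p(x,\cdot)$ and $\delta = T_p/(p-1)$. Since
$1/(1-\delta) = (p-1)/r_p$, for every $b$ and $1 \leq j \leq \nu$ we have
\begin{equation}\label{bias}
 \Prob\left(y \equiv b \bmod p^j \mid x\right) \leq \frac{p-1}{r_p\, p^j}.
\end{equation}
This defines the measure in Theorem \ref{mean}. Later stages do not alter the
distribution of the coordinates already chosen.

By a \emph{counting function} modulo $n$ we mean a sum of indicator functions
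of residue classes, with at most one class for each divisor of $n$. The divisor
1 is allowed. Call $\phi:[0,\infty)\to\mathbb{R}$ \emph{admissible} if it is
convex, non-decreasing and Lipschitz.

\begin{lemma}\label{comparison}
Let $N$ be a counting function modulo $Q_p$ and let $\phi$ be admissible. Under
the measure just constructed,
\[
 \E\,\phi(N) \leq \E\,\phi\left(2^{Z_{\lambda_p}}\right).
\]
\end{lemma}

We prove this lemma in the next section.

\begin{proof}[Deduction of Theorem \ref{mean}]
For $j \geq 1$ let
\[
 N_j(x) = \#\{d \mid Q_p : dp^j \in \cM,\ x \equiv a_{dp^j} \bmod d\}.
\]
Because the moduli are distinct, $N_j$ is a counting function modulo $Q_p$. The
uniform mean of $w_p(x,\cdot)$ is $\sum_j p^{-j}N_j(x)$. The numbers
$(p-1)p^{-j}$, $j \geq 1$, have sum 1. Hence Lemma \ref{fiber}, Jensen's
inequality and Lemma \ref{comparison} give, in turn,
\begin{align*}
 \E\, w_p &\leq \frac{1}{r_p}\,
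 \E\Bigl(\sum_{j \geq 1} \frac{p-1}{p^j} N_j - T_p\Bigr)_+ \\
 &\leq \frac{1}{r_p} \sum_{j \geq 1} \frac{p-1}{p^j}\, \E\,(N_j - T_p)_+
 \leq \frac{H_{T_p}(\lambda_p)}{r_p}.
\end{align*}
Now sum over $p$.
\end{proof}

The sum (\ref{mean_bound}) is evaluated term by term for $p \leq 23$ in Section
\ref{initial}. The remaining primes are treated in dyadic blocks in Section
\ref{asymptotic}.

\section{Convexity and the Poisson comparison}

The effect of a single prime is described by the following lemma.

\begin{lemma}\label{poisson}
Let $1 \leq r \leq p-1$, and let $X$ be the positive integer valued variable
with
\[
 \Prob(X>j) = \frac{p-1}{r\,p^j}, \qquad j \geq 1.
\]
Put $\lambda = \log(1+1/r)$. Then $\E\,\phi(X) \leq \E\,\phi(2^{Z_\lambda})$
for every admissible $\phi$.
\end{lemma}

\begin{proof}
For $u \geq 0$ let $Y_u$ be the geometric variable with
\[
 \pi_k(u) = \Prob(Y_u = k) = e^{-u}(1-e^{-u})^{k-1}, \qquad k \geq 1.
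\]
Then $\Prob(Y_\lambda>j) = (r+1)^{-j}$. Since $r+1 \leq p$, for each integer
$k \geq 1$ we have
\[
 \E\,(X-k)_+ = \frac{p^{1-k}}{r} \leq \frac{(r+1)^{1-k}}{r}
 = \E\,(Y_\lambda-k)_+ .
\]
On the positive integers, $\phi(s) = \phi(1) + \sum_{k \geq 1} c_k (s-k)_+$
with all $c_k \geq 0$. It follows that $\E\,\phi(X) \leq \E\,\phi(Y_\lambda)$.

The variable $Y_u$ is the size at time $u$ of a Yule process, in which each
individual splits in two at rate 1. We compare it with the process in which the
whole population doubles at rate 1. For $0 \leq u \leq \lambda$ set
\[
 \psi_u(s) = \E\,\phi\left(s\,2^{Z_{\lambda-u}}\right), \qquad
 F(u) = \sum_{k \geq 1} \pi_k(u)\,\psi_u(k).
\]
Each $\psi_u$ is convex. Direct differentiation gives
\[
 \pi_k' = (k-1)\pi_{k-1} - k\pi_k, \qquad
 \frac{\partial}{\partial u}\psi_u(s) = \psi_u(s) - \psi_u(2s).
\]
The $\pi_k$ decay geometrically and $\psi_u$ grows at most linearly, uniformly
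in $u$, so we may differentiate $F$ term by term:
\[
 F'(u) = \sum_{k \geq 1} \pi_k(u)
 \Bigl[k\bigl(\psi_u(k+1)-\psi_u(k)\bigr)
 - \bigl(\psi_u(2k)-\psi_u(k)\bigr)\Bigr].
\]
Every bracket is non-positive, by convexity. Therefore
\[
 \E\,\phi(Y_\lambda) = F(\lambda) \leq F(0) = \E\,\phi(2^{Z_\lambda}). \qedhere
\]
\end{proof}

The next proof combines this lemma with the convex comparison of \cite{DLLY26}.
We include the short argument for the case of the comparison that we need.

\begin{proof}[Proof of Lemma \ref{comparison}]
We use induction on $p$. For the least prime of $\cP$ we have $N \leq 1$ and
$\lambda_p=0$, so the claim holds. Assume it for $p$, and let $N$ be a counting
function modulo $Q_p\, p^\nu$. We must prove the bound with parameter
$\lambda_p^+$.

For $0 \leq j \leq \nu$, take the classes in $N$ whose modulus is exactly
divisible by $p^j$. Let $S_j(x)$ be the number of them whose condition modulo
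$Q_p$ is met by $x$, and let $D_j(x,y)$ be the number which contain $(x,y)$.
Each $S_j$ is a counting function modulo $Q_p$, and
\[
 N = S_0 + D_1 + \dots + D_\nu, \qquad 0 \leq D_j \leq S_j.
\]
Put $S_j=0$ for $j>\nu$, and $\sigma_j = S_0+\dots+S_j$. Add the terms $D_j$
one at a time. The increments of a convex function increase, so
\begin{align*}
 \phi(N) &\leq \phi(\sigma_0) + \sum_{j=1}^\nu
 \bigl(\phi(\sigma_{j-1}+D_j) - \phi(\sigma_{j-1})\bigr)\\
 &\leq \phi(\sigma_0) + \sum_{j=1}^\nu \frac{D_j}{S_j}
 \bigl(\phi(\sigma_j) - \phi(\sigma_{j-1})\bigr),
\end{align*}
where terms with $S_j=0$ are omitted.

Let $X$ be as in Lemma \ref{poisson} with $r=r_p$. By (\ref{bias}), the mean of
$D_j/S_j$ given $x$ is at most $\Prob(X>j)$. Since $\phi$ is non-decreasing,
summation by parts and then Jensen's inequality give
\[
 \E\bigl(\phi(N) \mid x\bigr)
 \leq \sum_{k \geq 1} \Prob(X=k)\,\phi(\sigma_{k-1})
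 \leq \sum_{k \geq 1} \frac{\Prob(X=k)}{k} \sum_{j=0}^{k-1} \phi(kS_j).
\]
Average over $x$ and apply the inductive hypothesis to the admissible functions
$s \mapsto \phi(ks)$. The result is
\[
 \E\,\phi(N) \leq \E\,\phi\left(X\,2^{Z_{\lambda_p}}\right).
\]
Finally, apply Lemma \ref{poisson} conditionally on $Z_{\lambda_p}$. A sum of
independent Poisson variables is Poisson, so the right side is at most
$\E\,\phi(2^{Z_{\lambda_p^+}})$.
\end{proof}

We close the section with the estimate which turns the sum (\ref{mean_bound})
into an integral.

\begin{lemma}\label{integral}
For every $p \in \cP$ and $T \geq 0$,
\[
 \frac{H_T(\lambda_p)}{r_p} \leq
 \int_{\lambda_p}^{\lambda_p^+} H_T(\lambda)\,d\lambda .
\]
\end{lemma}

\begin{proof}
For $c \geq 1$ we have $(cs-T)_+ \geq c\,(s-T)_+$. Take $c = 2^{Z_u}$ and
$s = 2^{Z_{\lambda_p}}$ to get $H_T(\lambda_p+u) \geq e^u H_T(\lambda_p)$. Now
integrate over $0 \leq u \leq \log(1+1/r_p)$.
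\end{proof}

\section{Explicit calculation in initial stages}\label{initial}

From $(s-T)_+ = s-T+(T-s)_+$ we obtain
\begin{align*}
 H_0(\lambda) &= e^\lambda, &
 H_2(\lambda) &= e^\lambda - 2 + e^{-\lambda},\\
 H_1(\lambda) &= e^\lambda - 1, &
 H_4(\lambda) &= e^\lambda - 4 + (3+2\lambda)e^{-\lambda}.
\end{align*}

For Theorem \ref{main} let $\cP$ be the set of odd primes, and choose the first
thresholds as in the following table. The last column is rounded up.

\begin{center}
\begin{tabular}{|c||c|c|l|c|}
\hline
$p$ & $T_p$ & $r_p$ & $e^{\lambda_p}$ & $H_{T_p}(\lambda_p)/r_p$\\
\hline
3 & 0 & 2 & 1 & 0.5000\\
5 & 1 & 3 & 1.5 & 0.1667\\
7 & 1 & 5 & 2 & 0.2000\\
11 & 2 & 8 & 2.4 & 0.1021\\
13 & 2 & 10 & 2.7 & 0.1071\\
17 & 4 & 12 & 2.97 & 0.0595\\
19 & 4 & 14 & 3.2175 & 0.0626\\
23 & 4 & 18 & 3.44732\dots & 0.0576\\
\hline
\end{tabular}
\end{center}

\noindent
Thus in the odd case
\begin{equation}\label{odd_initial}
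 \sum_{p \leq 23} \frac{H_{T_p}(\lambda_p)}{r_p} < 1.256, \qquad
 1.291 < \lambda_{29} < 1.29167.
\end{equation}

For Theorem \ref{general} let $\cP$ be the set of all primes, and take $T_p=0$
for $p \leq 23$. The term at such a prime is $e^{\lambda_p^+} - e^{\lambda_p}$,
so the sum telescopes. Since $\prod_{p \leq 23} p/(p-1) = 6.11291\dots$, in this
case
\begin{equation}\label{all_initial}
 \sum_{p \leq 23} \frac{H_{T_p}(\lambda_p)}{r_p} < 5.113, \qquad
 1.810 < \lambda_{29} < 1.81041.
\end{equation}

To treat the two cases together, put $\eta=0$ in the first and $\eta = 0.519$
in the second. In both cases
\begin{equation}\label{start}
 1.291 < \lambda_{29} - \eta < 1.29167.
\end{equation}

\section{Asymptotic estimates}\label{asymptotic}

For $t \geq 3$, the $t$th block consists of the primes with
$3 \cdot 2^t < p < 6 \cdot 2^t$. Every prime $p \geq 29$ lies in exactly one
block. On the $t$th block we take $T_p = 2^t$.

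Let $b_2 = 1.291$, let $b_3, \dots, b_{12}$ be as in the table below, and let
$b_t = b_{12} + (t-12)/10$ for $t>12$. In Appendix \ref{primes} we check that
\begin{equation}\label{boundaries}
 \lambda_p^+ \leq b_t + \eta \qquad \text{for all $p$ in the $t$th block.}
\end{equation}

The intervals $(\lambda_p, \lambda_p^+]$, $p \geq 29$, are disjoint, and by
(\ref{start}) they lie to the right of $b_2+\eta$. If a point of
$(\lambda_p,\lambda_p^+]$ exceeds $b_{t-1}+\eta$, then (\ref{boundaries}) shows
that $T_p \geq 2^t$. Since $H_T$ decreases with $T$, Lemma \ref{integral} gives
\begin{equation}\label{blocks}
 \sum_{p \geq 29} \frac{H_{T_p}(\lambda_p)}{r_p} \leq \sum_{t \geq 3} L_t,
 \qquad
 L_t = \int_{b_{t-1}+\eta}^{b_t+\eta} H_{2^t}(\lambda)\,d\lambda .
\end{equation}
The first ten integrals are evaluated in Appendix \ref{series}, which gives the
following upper bounds.

\begin{center}
\begin{tabular}{|c||c|c|c|}
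\hline
$t$ & $b_t$ & $L_t$, $\eta=0$ & $L_t$, $\eta=0.519$\\
\hline
3 & 1.506 & 0.178 & 0.564\\
4 & 1.680 & 0.122 & 0.423\\
5 & 1.870 & 0.110 & 0.411\\
6 & 2.030 & 0.074 & 0.298\\
7 & 2.213 & 0.067 & 0.288\\
8 & 2.359 & 0.041 & 0.188\\
9 & 2.493 & 0.026 & 0.130\\
10 & 2.616 & 0.016 & 0.086\\
11 & 2.729 & 0.010 & 0.055\\
12 & 2.835 & 0.006 & 0.034\\
\hline
sum & & 0.650 & 2.477\\
\hline
\end{tabular}
\end{center}

For $t \geq 13$ a second moment is enough. The inequality
$(s-T)_+ \leq s^2/(4T)$ gives $H_T(\lambda) \leq e^{3\lambda}/(4T)$, and so
\[
 \sum_{t \geq 13} L_t \leq
 e^{3\eta}\sum_{t \geq 13} \frac{e^{3b_t} - e^{3b_{t-1}}}{12 \cdot 2^t}
 = \frac{e^{3\eta}\, e^{8.505}\,(e^{0.3}-1)}
 {12 \cdot 2^{13}\,(1-e^{0.3}/2)} < 0.0541\, e^{3\eta}.
\]
This is less than $0.055$ when $\eta=0$, and less than $0.257$ when
$\eta = 0.519$.

Insert these estimates, with (\ref{odd_initial}) and (\ref{blocks}), in Theorem
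\ref{mean}. For odd moduli we find
\[
 \E\, w < 1.256 + 0.650 + 0.055 = 1.961 < 2.
\]
For arbitrary moduli, (\ref{all_initial}) gives instead
\[
 \E\, w < 5.113 + 2.477 + 0.257 = 7.847 < 8.
\]
This proves Theorems \ref{main} and \ref{general}.

\appendix

\section{Poisson integrals}\label{series}

For a function $g$ of at most exponential growth,
\[
 \frac{d}{d\lambda}\,\E\, g(Z_\lambda)
 = \E\bigl(g(Z_\lambda+1) - g(Z_\lambda)\bigr).
\]
Take $g(z)=0$ for $z \leq t$ and $g(t+i) = 2^t(2^i-1-i)$ for $i \geq 0$. Then
$g(z+1)-g(z) = (2^z-2^t)_+$, so an antiderivative of $H_{2^t}$ is
\[
 I_t(\lambda) = 2^t e^{-\lambda} \sum_{i \geq 2} (2^i-1-i)\,
 \frac{\lambda^{t+i}}{(t+i)!}.
\]
Thus $L_t = I_t(b_t+\eta) - I_t(b_{t-1}+\eta)$. For $t \geq 3$ and
$\lambda \leq 3.36$, each term with $i>12$ is less than half of the one before.
The terms with $i>12$ therefore contribute less than the term with $i=12$.
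Summing the series gives the following values, each within $10^{-4}$.

\begin{center}
\begin{tabular}{|c||c|c||c|c|}
\hline
$t$ & $I_t(b_{t-1})$ & $I_t(b_t)$ & $I_t(b_{t-1}+0.519)$ & $I_t(b_t+0.519)$\\
\hline
3 & 0.1666 & 0.3438 & 0.8139 & 1.3768\\
4 & 0.1474 & 0.2690 & 0.7467 & 1.1687\\
5 & 0.1127 & 0.2218 & 0.6108 & 1.0210\\
6 & 0.0919 & 0.1650 & 0.5198 & 0.8170\\
7 & 0.0670 & 0.1329 & 0.4029 & 0.6901\\
8 & 0.0534 & 0.0935 & 0.3333 & 0.5203\\
9 & 0.0368 & 0.0626 & 0.2440 & 0.3737\\
10 & 0.0241 & 0.0398 & 0.1702 & 0.2559\\
11 & 0.0149 & 0.0241 & 0.1131 & 0.1671\\
12 & 0.0088 & 0.0140 & 0.0717 & 0.1049\\
\hline
\end{tabular}
\end{center}

\section{Explicit prime number estimates}\label{primes}

Here we prove (\ref{boundaries}). The blocks $t=3,4,5,6$ contain $6$, $9$, $19$
and $33$ primes. The sums of $\log(1+1/r_p)$ over these blocks are less than
\[
 0.21408, \qquad 0.17410, \qquad 0.19006, \qquad 0.15948.
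\]
Together with (\ref{start}), this gives (\ref{boundaries}) for $t \leq 6$.

For the later blocks we use Theorem 5 of Rosser and Schoenfeld \cite{RS62}.

\begin{theorem*}
Let $B = 0.261497\dots$ be Mertens' constant. For $x \geq 286$,
\[
 \sum_{p \leq x} \frac1p < \log\log x + B + \frac{1}{2(\log x)^2}.
\]
\end{theorem*}

Direct summation gives $\sum_{p \leq 384} 1/p > 2.05 > \log\log 384 + B$. If
$p$ lies in a block with $t \geq 7$, then $p \geq 3T_p+1$ and $T_p \geq 128$,
so that
\[
 \log\left(1+\frac{1}{r_p}\right) \leq \frac{1}{p-1-T_p}
 \leq \frac{3T_p+1}{2T_p}\cdot\frac1p < \frac{1.504}{p}.
\]
Hence, with $x = 6 \cdot 2^t$, every prime in the $t$th block satisfies
\[
 \lambda_p^+ - \eta \leq 2.030 + 1.504
 \left(\log\frac{\log x}{\log 384} + \frac{1}{2(\log x)^2}\right).
\]
For $7 \leq t \leq 12$, the number $b_t$ is the right side rounded up to three
decimal places. For $t \geq 12$, replacing $t$ by $t+1$ increases the right side
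by at most
\[
 1.504\,\log\left(1+\frac{\log 2}{\log 24576}\right) < 0.1.
\]
This completes the proof of (\ref{boundaries}).

\section{Two consequences of Theorem \ref{main}}\label{consequences}

\subsection*{The theorem of Hough and Nielsen}
Suppose that $a_m \bmod m$, $m \in \cM$, is a distinct covering with all moduli
prime to 6. Choose a prime $P>3$ dividing no modulus. For $1 \leq j \leq P$ and
$m \in \cM$, form the classes
\[
 3^{j-1} \bmod 3^j, \qquad
 (2\cdot 3^{j-1} \bmod 3^j) \cap (a_m \bmod m), \qquad
 (0 \bmod 3^j) \cap (j \bmod P).
\]
The first two kinds cover the integers not divisible by $3^P$, and the third
kind covers the rest. The moduli $3^j$, $3^jm$ and $3^jP$ are odd and distinct,
and none of them belongs to $\cM$. With the original classes we obtain an odd
distinct 2-fold covering, contrary to Theorem \ref{main}.

\subsection*{The polynomials $x^n+f(x)$}
The passage from polynomials to congruences follows Schinzel \cite{S67}. A
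polynomial $g$ is reciprocal if $g(x) = \pm x^{\deg g}g(1/x)$. The
non-reciprocal part of a polynomial is what remains when its irreducible
reciprocal factors are removed. We need the following case of a theorem of
Schinzel, in the form given by Filaseta, Ford and Konyagin \cite{FFK00}.

\begin{theorem*}
Let $f \in \zed[x]$ with $f(0) \neq 0$. For all large $n$, the non-reciprocal
part of $x^n+f(x)$ is irreducible or $\pm1$, unless $-f$ is an $\ell$th power
for a prime $\ell \mid n$, or $f$ is 4 times a fourth power and $4 \mid n$.
\end{theorem*}

\begin{proof}[Proof of Corollary \ref{polynomial}]
A root $\zeta$ of a reciprocal factor of $x^n+f(x)$ satisfies
$f(\zeta)f(1/\zeta)=1$. This equation has finitely many solutions, since
$f(0) \neq 0$ and $f \neq \pm1$. A solution which is not a root of unity is a
root of $x^n+f(x)$ for at most one $n$. A root of unity is not a repeated root
when $n$ is large, because then $|f'(\zeta)|<n$. So for large $n$ the
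irreducible reciprocal factors are cyclotomic and occur once each.

Let $\cM$ be the finite set of $m$ such that the cyclotomic polynomial $\Phi_m$
divides $x^n+f(x)$ for some $n$. For each $m \in \cM$ these $n$ form one class
$a_m \bmod m$. We have $1 \notin \cM$, since $f(1) \neq -1$. It suffices to find
a progression of $n$ which avoids the exceptions in the theorem above, and on
which at most two of the congruences $n \equiv a_m \bmod m$ hold.

If $f$ is 4 times a fourth power, then $f(\zeta)$ is not a unit for any root of
unity $\zeta$, so $\cM$ is empty. Let $R$ be the product of the finitely many
primes $\ell$ for which $-f$ is an $\ell$th power. In the case just mentioned
we take $n \equiv 1 \bmod 2R$ and are done. Otherwise we impose
$n \equiv 1 \bmod R$, which avoids the exceptions.

Suppose that a prime $\ell \mid R$ divides some $m \in \cM$. Write $-f=g^\ell$
and let $\zeta$ be a primitive $m$th root of unity. Then
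$g(\zeta)^\ell = \zeta^{a_m}$, so $g(\zeta)$ is a root of unity in
$\mathbb{Q}(\zeta)$. It follows that $\ell \mid a_m$, so the congruence modulo
$m$ fails on our progression. We may therefore discard such $m$ and assume that
every $m \in \cM$ is prime to $R$.

Let $m,m' \in \cM$ have the same odd part $d$. Modulo 2, the polynomial $\Phi_d$
divides both $\Phi_m$ and $\Phi_{m'}$, and hence divides $x^{a_m}-x^{a_{m'}}$.
The roots of $\Phi_d$ in characteristic 2 have order $d$, so
$a_m \equiv a_{m'} \bmod d$. The odd parts $d>1$ thus carry a well-defined
distinct system with odd moduli. By Theorem \ref{main} we can fix $n$ modulo
their least common multiple so that at most one of these congruences holds. Call
its modulus $d$, if there is one.

The only moduli in $\cM$ whose congruences can still hold are of the form $2^j$
with $j \geq 1$, or $2^jd$ with $j \geq 0$. Let $2^K$ be the largest power of 2
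dividing a member of $\cM$, with $K=0$ if $\cM$ is empty. As $n$ varies modulo
$2^K$, the average number of congruences which hold is strictly less than
\[
 \sum_{j \geq 1} 2^{-j} + \sum_{j \geq 0} 2^{-j} = 3.
\]
So there is a residue modulo $2^K$ for which at most two hold. The conditions
imposed on $n$ have pairwise coprime moduli, and the large $n$ satisfying them
form the required progression.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBMST21}
P.~Balister, B.~Bollob\'as, R.~Morris, J.~Sahasrabudhe and M.~Tiba,
\emph{The Erd\H{o}s--Selfridge problem with square-free moduli},
Algebra Number Theory 15 (2021), 609--626.

\bibitem{BBMST22}
P.~Balister, B.~Bollob\'as, R.~Morris, J.~Sahasrabudhe and M.~Tiba,
\emph{On the Erd\H{o}s covering problem: the density of the uncovered set},
Invent. Math. 228 (2022), 377--414.

\bibitem{BW26}
P.~Balister and T.~Walker Mackay,
\emph{Multiple coverings of the integers by arithmetic progressions},
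arXiv:2611.36338.

\bibitem{DLLY26}
X.~Dai, H.~Li, J.~Li and S.~Yi,
\emph{On the moduli of distinct covering systems}, arXiv:2611.15110.

\bibitem{E50}
P.~Erd\H{o}s, \emph{On integers of the form $2^k+p$ and some related problems},
Summa Brasil. Math. 2 (1950), 113--123.

\bibitem{FFK00}
M.~Filaseta, K.~Ford and S.~Konyagin,
\emph{On an irreducibility theorem of A.~Schinzel associated with coverings of
the integers}, Illinois J. Math. 44 (2000), 633--643.

\bibitem{Ha15}
J.~Harrington, \emph{Two questions concerning covering systems},
Int. J. Number Theory 11 (2015), 1739--1750.

\bibitem{H15}
R.~D. Hough, \emph{Solution of the minimum modulus problem for covering
systems}, Ann. of Math. (2) 181 (2015), 361--382.

\bibitem{HN19}
R.~D. Hough and P.~P. Nielsen,
\emph{Covering systems with restricted divisibility},
Duke Math. J. 168 (2019), 3261--3295.

\bibitem{RS62}
J.~B. Rosser and L.~Schoenfeld,
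\emph{Approximate formulas for some functions of prime numbers},
Illinois J. Math. 6 (1962), 64--94.

\bibitem{S67}
A.~Schinzel, \emph{Reducibility of polynomials and covering systems of
congruences}, Acta Arith. 13 (1967), 91--101.

\end{thebibliography}

\end{document}
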